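\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Lie}{\mathcal L}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{The critical metrics of a closed contact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the variational problem of Chern, Hamilton and Tanno in every dimension. A closed contact metric manifold is critical for the energy $\int|\Lie_\xi g|^2$ if and only if it is K-contact or is modelled on the unit tangent bundle of a real, complex, quaternionic or octonionic hyperbolic space, with one of an explicit family of metrics. The main step is to show that a Reeb flow with a smooth partially hyperbolic splitting and a slowly growing centre is Anosov. We also compute the infimum of the energy, for an arbitrary contact form, in terms of Lyapunov exponents.
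\end{abstract}

\maketitle

\section{Introduction}

A metric $g$ associated to a contact form $\eta$ on a closed manifold $M^{2n+1}$ is called \emph{critical} if it is a stationary point, among all metrics associated to $\eta$, of the energy
\begin{equation}\label{energy}
\E(g)=\frac14\int_M|\Lie_\xi g|^2\,dv=\int_M|h|^2\,dv=\int_M\bigl(2n-\Ric(\xi,\xi)\bigr)\,dv .
\end{equation}
Here $\xi$ is the Reeb vector field and $h=\frac12\Lie_\xi\varphi$. This functional was proposed by Chern and Hamilton \cite{CH} in dimension three as a way of selecting a best metric for a contact form. It was studied in all dimensions by Blair \cite{Blair84} and Tanno \cite{Tanno}. Its Euler--Lagrange equation is
\begin{equation}\label{EL}
\nabla_\xi h=2h\varphi .
\end{equation}
The problem is to decide which contact forms admit a critical metric, and what these metrics are.

K-contact metrics are critical, because their energy is zero. They are the only critical metrics when the contact form is regular or almost regular (\cite{Blair84}, \cite{Ruk}). Blair \cite{Blair91} found a second source of examples in the unit tangent bundles of manifolds of constant curvature $-1$. These are contact metric $(\kappa,\mu)$-spaces \cite{BKP} with $\mu=2$, and they are Tanaka--Webster parallel \cite{BC}. Both kinds of example appear in the work of Cappelletti Montano \cite{CM}. By rescaling the metric along the two Legendre foliations of a $(\kappa,\mu)$-space, he obtained a compatible Sasakian structure when the Boeckx invariant satisfies $|I_M|>1$, and a compatible $(\kappa',2)$-structure when $|I_M|<1$. In both cases the rescaled metric is critical.

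In dimension three the problem was settled by Mitsumatsu, Peralta-Salas and Slobodeanu and, independently, by Hozoori.

\begin{theorem}[\cite{MPS}, \cite{Hoz}]
A contact form on a closed $3$-manifold admits a critical metric if and only if it admits a Sasakian metric or its Reeb flow is smoothly conjugate to an algebraic Anosov flow modelled on $\widetilde{SL}(2,\R)$.
\end{theorem}

In higher dimensions there is a further difficulty. The operator $h$ may have a non-trivial kernel in the contact distribution without vanishing, and then the Reeb flow is not Anosov. Equation \eqref{EL} does not exclude this locally (Remark \ref{local}).

In this paper we give the classification in all dimensions (Theorem \ref{main}). \emph{A critical metric on a closed contact manifold is either K-contact or locally isomorphic to one of the homogeneous structures of \S\ref{models} on the unit tangent bundle $T_1N$ of a real, complex, quaternionic or octonionic hyperbolic space $N$.} In the second case, if $n\geq2$, then $M=\Gamma\backslash T_1N$ for a cocompact lattice $\Gamma$. No integrability of the underlying CR structure is assumed. The real hyperbolic spaces give the $(\kappa,2)$-spaces, whereas the other models are not $(\kappa,\mu)$-spaces.

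The kernel of $h$ is excluded by a theorem about Reeb flows which involves no associated metric (Theorem \ref{ph}). Suppose that the contact distribution has a smooth invariant splitting $E^+\oplus E^0\oplus E^-$, where $E^+$ and $E^-$ are expanded and contracted more than twice as fast as $E^0$. Then $E^0=0$. This extends to partially hyperbolic flows the rigidity theorem of Benoist, Foulon and Labourie \cite{BFL} for contact Anosov flows. From their work we borrow the invariant connection on $\det E^+$ and the idea of integrating powers of its curvature against powers of $d\eta$. We show that, when $E^0\neq0$, these integral identities contradict Bott's vanishing theorem \cite{Bott}. The argument does not need ergodicity.

We then determine the infimum of the energy for every contact form (Theorem \ref{inf}):
\begin{equation*}
\inf_g\E(g)=2\int_M(\chi_1^2+\dots+\chi_n^2)\,dv,
\end{equation*}
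where $\pm\chi_i$ are the Lyapunov exponents of the Reeb flow. For Anosov Reeb flows in dimension three this formula is due to Hozoori \cite{Hoz}. Our proof uses the barycentre construction of Bochi and Navas \cite{BN}.

Finally, we derive some consequences. Among them are a sharp inequality between $\Ric(\xi,\xi)$ and the entropy, and the fact that, on a closed manifold with $|I_M|<1$, the $(\kappa,\mu)$-nullity condition follows from its restriction to the Jacobi operator.

\section{Preliminaries}

\subsection{Contact geometry}

Manifolds are connected, and all objects are of class $C^\infty$. We follow the conventions of \cite{Blair}. A contact metric structure $(\varphi,\xi,\eta,g)$ satisfies
\begin{equation*}
\varphi^2=-I+\eta\otimes\xi,\qquad \eta=g(\cdot,\xi),\qquad d\eta(X,Y)=g(X,\varphi Y),
\end{equation*}
and $g$ is then said to be \emph{associated} to $\eta$. We write $\D=\ker\eta$ and denote the Reeb flow by $\psi_t$. All associated metrics have the same volume element $dv$, which is preserved by $\psi_t$. The operator $h$ is symmetric, anticommutes with $\varphi$ and annihilates $\xi$. It vanishes exactly when the structure is \emph{K-contact}.

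It is convenient to use the symmetric operator $S:=h\varphi$. It also anticommutes with $\varphi$, and it has the same eigenvalues as $h$. We have $\nabla\xi=-\varphi+S$ and $\nabla_\xi\varphi=0$. Hence
\begin{equation}\label{lie}
\Lie_\xi g=2g(S\,\cdot,\cdot),\qquad
\Lie_\xi S=\nabla_\xi S-[\nabla\xi,S]=(\nabla_\xi h)\varphi+2h .
\end{equation}
So \eqref{EL} is equivalent to $\Lie_\xi S=0$. In that case the first identity in \eqref{lie} integrates to
\begin{equation}\label{growth}
\psi_t^*g=g(e^{2tS}\,\cdot,\cdot).
\end{equation}
Thus, for a critical metric, $d\psi_t$ preserves the eigenspaces of $S$, and it multiplies lengths by $e^{\lambda t}$ on the eigenspace of $\lambda$.

A contact metric manifold is a \emph{$(\kappa,\mu)$-space} if
\begin{equation*}
R_{XY}\xi=\kappa(\eta(Y)X-\eta(X)Y)+\mu(\eta(Y)hX-\eta(X)hY)
\end{equation*}
for some constants $\kappa,\mu$. In that case $h^2=(\kappa-1)\varphi^2$ and $\nabla_\xi h=\mu h\varphi$ (\cite{BKP}). For $\kappa<1$ the Boeckx invariant \cite{Boeckx} is $I_M=(1-\frac\mu2)/\sqrt{1-\kappa}$.

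\subsection{The rank one models}\label{models}

Let $N^{n+1}$ be a symmetric space of negative curvature, that is, a real, complex, quaternionic or octonionic hyperbolic space with any scaling. Let $\eta$ be the Liouville form on $T_1N$. Its Reeb flow is the geodesic flow. We identify $\D_v$ with the space of initial data $(w,w')\in v^\perp\times v^\perp$ of normal Jacobi fields. Then
\begin{equation*}
2d\eta\bigl((w_1,w_1'),(w_2,w_2')\bigr)=\langle w_1',w_2\rangle-\langle w_1,w_2'\rangle .
\end{equation*}
The space $v^\perp$ splits into the eigenspaces $V_k$ of the Jacobi operator, with eigenvalues $-k^2$. Here $k$ takes one positive value $k_0$ in the real case, and two values $k_0,2k_0$ otherwise. The identity component of the stabilizer of $v$ acts irreducibly on each $V_k$. Put $E(\pm k)=\{(w,\pm kw):w\in V_k\}$.

Choose constants $c_k>0$. Define a metric $g$ by declaring $\R\xi$ and the bundles $E(\pm k)$ mutually orthogonal, with
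\begin{equation}\label{model}
|\xi|=1,\qquad |(w,\pm kw)|^2=c_k^{\pm1}\,k\,|w|^2 .
\end{equation}
Since $d\eta((w_1,kw_1),(w_2,-kw_2))=k\langle w_1,w_2\rangle$, this metric is associated to $\eta$. It is invariant under all isometries of $N$. The Jacobi field with initial data $(w,\pm kw)$ is $e^{\pm kt}$ times a parallel field. Hence $S=\pm k$ on $E(\pm k)$, and $\Lie_\xi S=0$. We call these solutions of \eqref{EL} the \emph{rank one models}.

Suppose that $N$ is real hyperbolic. For $c_{k_0}=1$ the model is a $\D$-homothetic deformation of the standard structure on the unit tangent bundle of the space of curvature $-1$. The other values of $c_{k_0}$ are obtained by pulling back by the flow. These models are therefore $(\kappa,2)$-spaces (\cite{BKP}). In the remaining models $h$ has four non-zero eigenvalues, so they are not $(\kappa,\mu)$-spaces.

\subsection{Results used in the proofs}

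We shall need the following three theorems. The second serves only for the last assertion of Theorem \ref{ph}.

\begin{theorem}[Nomizu, Kobayashi; see {\cite[Ch.~X]{KN}}, {\cite[Ch.~I]{Kow}}]\label{nomizu}
Let $\bar\nabla$ be a complete linear connection on a simply connected manifold, with parallel torsion $\bar T$ and parallel curvature $\bar R$. Then the manifold is a reductive homogeneous space $G/L$ of its transvection group $G$. This is a connected normal subgroup of the affine group, and it preserves every parallel tensor field. The isotropy representation is faithful. If $\mathfrak g=\mathfrak l\oplus\mathfrak m$ is the reductive decomposition, then at the origin
\begin{equation*}
\bar T(X,Y)=-[X,Y]_{\mathfrak m},\qquad \bar R(X,Y)Z=-[[X,Y]_{\mathfrak l},Z]\qquad(X,Y,Z\in\mathfrak m).
\end{equation*}
\end{theorem}

\begin{theorem}[\cite{BFL}]\label{bfl}
Suppose that a Reeb flow on a closed manifold is Anosov, with $C^\infty$ stable and unstable bundles. Then, up to finite coverings and a smooth reparametrization, it is smoothly conjugate to the geodesic flow of a closed locally symmetric space of negative curvature.
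\end{theorem}

The \emph{barycentre} $b(m)$ of a compactly supported probability measure $m$ on a Hadamard manifold is the minimum point of $y\mapsto\int\dist(y,z)^2\,dm(z)$. This function has positive definite Hessian. So $b(m)$ is unique, is equivariant under isometries, and depends smoothly on parameters.

\begin{theorem}[{\cite[Theorem 6.3]{Sturm}}]\label{sturm}
For every coupling $\pi$ of two such measures $m,m'$, one has $\dist(b(m),b(m'))\leq\int\dist(z,z')\,d\pi(z,z')$.
\end{theorem}

\section{The main results}

We begin with the theorem on Reeb flows. The norms in its statement refer to any Riemannian metric.

\begin{theorem}\label{ph}
Let $(M^{2n+1},\eta)$ be a closed contact manifold. Let $\D=E^+\oplus E^0\oplus E^-$ be a smooth splitting, invariant under the Reeb flow, with $E^0\neq\D$. Suppose that there are constants $C>0$ and $a>2b\geq0$ such that, for all $t\geq0$,
\begin{equation*}
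\|d\psi_{-t}|_{E^+}\|\leq Ce^{-at},\qquad
\|d\psi_{t}|_{E^-}\|\leq Ce^{-at},\qquad
\|d\psi_{\pm t}|_{E^0}\|\leq Ce^{bt}.
\end{equation*}
Then $E^0=0$. Consequently the flow is Anosov and is as described in Theorem \ref{bfl}.
\end{theorem}

\begin{proof}
Put $E^c=E^0\oplus\R\xi$.

\emph{Step 1: invariant tensors.} Let $\beta$ be a smooth $2$-form invariant under the flow. Take $u\in E^\pm$ and $v\in E^\pm\oplus E^c$. Then $\beta(u,v)=\beta(d\psi_{\mp t}u,d\psi_{\mp t}v)=O(e^{(b-a)t})$ as $t\to+\infty$. Hence
\begin{equation}\label{vanish}
\beta(E^\pm,E^\pm\oplus E^c)=0 .
\end{equation}
Applying this to $d\eta$, we get $d\eta=\omega_0+\omega_1$, where $\omega_0$ is a non-degenerate form on $E^0$ and $\omega_1$ is a non-degenerate pairing of $E^+$ with $E^-$. Each is extended by zero on the other summands. In particular $\dim E^+=\dim E^-=q\geq1$ and $\dim E^0=2r$, with $n=q+r$.

The distribution $E^c\oplus E^-$ is integrable. Indeed, the $E^+$-component $F(u,v)$ of the bracket of two of its sections is an invariant tensor. So
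\begin{equation*}
F(u,v)=d\psi_{-t}F(d\psi_tu,d\psi_tv)=O(e^{(2b-a)t}),
\end{equation*}
and $F=0$. Reversing time, we see that $E^c\oplus E^+$ is integrable too.

\emph{Step 2: a $1$-form.} Passing to a double cover if necessary, we may assume that $E^+$ is orientable. Choose a $q$-form $\upsilon^+$ with kernel $E^c\oplus E^-$. Let $\upsilon^-$ be the $q$-form with kernel $E^c\oplus E^+$ such that $\upsilon^+\wedge\upsilon^-=\omega_1^q$. By the Frobenius theorem $d\upsilon^\pm=\tau^\pm\wedge\upsilon^\pm$, where the $1$-form $\tau^\pm$ is uniquely determined on $\ker\upsilon^\pm$ and arbitrary on $E^\pm$. Define
\begin{equation*}
\tau=\tau^+\ \text{ on } E^c\oplus E^-,\qquad \tau=-\tau^-\ \text{ on }E^+,\qquad \Omega=d\tau .
\end{equation*}
If $\upsilon^+$ is replaced by $e^f\upsilon^+$, then $\upsilon^-$ is replaced by $e^{-f}\upsilon^-$ and $\tau$ by $\tau+df$.

Write $\psi_t^*\upsilon^+=e^{f_t}\upsilon^+$. The flow preserves the splitting and $\omega_1$, so $\psi_t^*\tau=\tau+df_t$. Therefore $\Omega$ is invariant. Differentiating $d\upsilon^+=\tau\wedge\upsilon^+$ gives $\Omega\wedge\upsilon^+=0$, so $\Omega$ vanishes on $\ker\upsilon^+$. Together with \eqref{vanish}, this shows that
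\begin{equation}\label{kernel}
E^c\subset\ker\Omega .
\end{equation}
In particular $\Omega^{q+1}=0$, which is Bott's vanishing theorem in this situation.

We can also arrange that $\tau(\xi)>0$. Since $\Lie_\xi\upsilon^+=\tau(\xi)\upsilon^+$, we have $f_t=\int_0^t\tau(\xi)\circ\psi_s\,ds$. As $E^+$ is uniformly expanded, $f_T>0$ on $M$ for some $T>0$. The function $f=\frac1T\int_0^Tf_t\,dt$ satisfies $\tau(\xi)+\xi(f)=f_T/T$. So it suffices to replace $\upsilon^+$ by $e^f\upsilon^+$.

\emph{Step 3: an integral identity.} Assume that $r\geq1$. By \eqref{kernel} there are smooth invariant functions $p_j$ such that
\begin{equation*}
\Omega^j\wedge\omega_1^{q-j}=p_j\,\omega_1^q\qquad(0\leq j\leq q).
\end{equation*}
We have $p_0=1$. Let $j$ be the largest index for which $p:=p_j$ is not identically zero. Then $j\leq q\leq n-1$, so we may define
\begin{equation*}
\Theta=\tau\wedge\eta\wedge\Omega^j\wedge(d\eta)^{n-1-j},\qquad \nu=\eta\wedge\omega_1^q\wedge\omega_0^r .
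\end{equation*}
The form $\nu$ is a volume form, and we orient $M$ by it. We have
\begin{equation*}
d\Theta=\eta\wedge\Omega^{j+1}\wedge(d\eta)^{n-1-j}-\tau\wedge\Omega^j\wedge(d\eta)^{n-j}.
\end{equation*}
The first term is zero. Indeed, it is a multiple of $p_{j+1}\nu$ if $j<q$, and it contains $\Omega^{q+1}$ if $j=q$. In the second term, $\Omega^j\wedge(d\eta)^{n-j}=\binom{n-j}{r}p\,\omega_1^q\wedge\omega_0^r$. Hence
\begin{equation}\label{dtheta}
d\Theta=-\binom{n-j}{r}\,\tau(\xi)\,p\,\nu ,
\end{equation}
where the binomial coefficient is positive because $n-j\geq r$.

Since $p$ is invariant, $dp$ vanishes on $\xi$, and it vanishes on $E^\pm$ by the contraction estimates. Thus $dp\wedge\omega_0^r=0$. For reasons of degree, only the powers $\omega_0^{r-1}$ and $\omega_0^r$ contribute to $\Omega^j\wedge(\omega_0+\omega_1)^{n-1-j}$. It follows that
\begin{equation}\label{dptheta}
dp\wedge\Theta=\binom{n-1-j}{r-1}\,p\;dp\wedge\tau\wedge\eta\wedge\omega_1^q\wedge\omega_0^{r-1}=p\,u\,\nu
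\end{equation}
for some smooth function $u$.

Let $\sigma_\varepsilon(s)=s/\sqrt{s^2+\varepsilon}$. Apply Stokes' theorem to $\sigma_\varepsilon(p)\Theta$. By \eqref{dtheta} and \eqref{dptheta},
\begin{equation*}
\binom{n-j}{r}\int_M\sigma_\varepsilon(p)\,p\,\tau(\xi)\,\nu=\int_M p\,\sigma_\varepsilon'(p)\,u\,\nu .
\end{equation*}
The functions $s\sigma'_\varepsilon(s)=\varepsilon s(s^2+\varepsilon)^{-3/2}$ are bounded by $1$ and tend to zero pointwise as $\varepsilon\to0$. By dominated convergence, $\int_M|p|\,\tau(\xi)\,\nu=0$. This is impossible, since $\tau(\xi)>0$ and $p\not\equiv0$. Therefore $r=0$.
\end{proof}

\begin{remark}
The condition $a>2b$ cannot be weakened to $a\geq2b$. On the unit tangent bundle of a closed complex hyperbolic manifold of complex dimension at least two, take $E^\pm=E(\pm2k_0)$ and $E^0=E(k_0)\oplus E(-k_0)$. Then the estimates hold with $a=2b$, and $E^0\neq0$.
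\end{remark}

To apply Theorem \ref{ph} to a critical metric, we must know that the eigenspaces of $S$ form smooth bundles on the whole manifold.

\begin{lemma}\label{constant}
If $g$ is a critical metric on a closed contact manifold, then the eigenvalues of $S$ are constant.
\end{lemma}

\begin{proof}
Let $U$ be the set of points near which $S|_\D$ has a constant number of distinct eigenvalues. It is open, dense and invariant. On each component of $U$ the eigenvalues are smooth invariant functions, and their eigenspaces form smooth invariant bundles.

By Poincar\'e recurrence, almost every $x\in U$ returns to any given neighbourhood of itself at arbitrarily large positive and negative times. Fix such a point and a small compact neighbourhood $V\subset U$ of it. In the rest of the proof, $t$ ranges over the return times to the interior of $V$. Let $\lambda$ be an eigenvalue function with $\lambda(x)\neq0$, of multiplicity $m$. We claim that $d\lambda_x=0$.

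Clearly $d\lambda(\xi)=0$. Let $Y\in\D_x$ be an eigenvector with eigenvalue $\lambda'$. By \eqref{growth}, $d\lambda(Y)=d\lambda(d\psi_tY)=O(e^{\lambda't})$. So $d\lambda(Y)=0$ if $\lambda'\neq0$.

Suppose that $\lambda'=0$. On $V$, let $\upsilon$ be a unit volume form of the eigenbundle of $\lambda$, extended by zero on the orthogonal complement. Near $x$ we have $\psi_t^*\upsilon=\pm e^{m\lambda t}\upsilon$, and hence
\begin{equation*}
\psi_t^*d\upsilon=\pm e^{m\lambda t}\,(d\upsilon+mt\,d\lambda\wedge\upsilon).
\end{equation*}
Evaluate this at $x$ on $Y$ and a basis of the eigenspace of $\lambda$. The left hand side is $O(e^{m\lambda t})$, because $d\upsilon$ is bounded on $V$. So $t\,d\lambda(Y)$ is bounded, and $d\lambda(Y)=0$. This proves the claim.

It follows that, for every $i\geq2$, the differential of the smooth function $\tr S^i$ vanishes almost everywhere in $U$, and hence everywhere in $M$. As $\tr S=0$, the characteristic polynomial of $S$ is constant.
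\end{proof}

We can now prove the classification.

\begin{theorem}\label{main}
Let $(M^{2n+1},\varphi,\xi,\eta,g)$ be a closed contact metric manifold. Then $g$ is critical if and only if one of the following holds:
\begin{enumerate}
\item[(I)] the structure is K-contact;
\item[(II)] the universal cover of $M$ is isomorphic, as a contact metric manifold, to the universal cover of a rank one model $T_1N$.
\end{enumerate}
In case {\rm (II)}, if $n\geq2$, then $M=\Gamma\backslash T_1N$, where $\Gamma$ is a discrete cocompact group of isometries of $N$ acting freely on $T_1N$.
\end{theorem}

\begin{proof}
We have seen that the structures (I) and (II) satisfy \eqref{EL}. Conversely, suppose that $g$ is critical and not K-contact. By Lemma \ref{constant}, $\D$ is the sum of the smooth invariant eigenbundles of $S$. Let $E^+$, $E^0$ and $E^-$ be the sums corresponding to the positive, zero and negative eigenvalues. By \eqref{growth}, Theorem \ref{ph} applies with $b=0$. Hence $S$ is invertible on $\D$. We obtain an orthogonal splitting
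\begin{equation*}
TM=\bigoplus_\lambda E(\lambda),\qquad E(0)=\R\xi,
\end{equation*}
into eigenbundles of $S$. We denote the projections by $\pi_\lambda$.

\emph{Step 1: an invariant connection.} The following is a variant of the connections used in \cite{Kanai}, \cite{BFL} and of the bi-Legendrian connection (see \cite{CM}). Set $\bar\nabla\xi=0$. For sections $Y$ of $E(\lambda)$ and $X$ of $E(\lambda')$, with $\lambda,\lambda'\neq0$, set
\begin{equation*}
\bar\nabla_\xi Y=[\xi,Y]+\lambda Y,\qquad
\bar\nabla_XY=\begin{cases}\pi_\lambda[X,Y],&\lambda'\neq\lambda,\\ \pi_\lambda\nabla_XY,&\lambda'=\lambda.\end{cases}
\end{equation*}
This defines a linear connection which preserves each $E(\lambda)$. By the Koszul formula, the last expression depends only on $\pi_\lambda$ and on $g|_{E(\lambda)}$, and it does not change when $g|_{E(\lambda)}$ is multiplied by a constant. By \eqref{growth}, $\bar\nabla$ is therefore invariant under the flow.

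We claim that \emph{a covariant tensor field $P$ with $\psi_t^*P=e^{wt}P$, for a constant $w$, is $\bar\nabla$-parallel.} Take $Y_i\in E(\lambda_i)$. Since $P$ is bounded, \eqref{growth} gives
\begin{equation}\label{weight}
P(Y_1,\dots,Y_m)=0\quad\text{unless}\quad\lambda_1+\dots+\lambda_m=w .
\end{equation}
The same rule applies to $\bar\nabla P$, because $\psi_t^*\bar\nabla P=e^{wt}\bar\nabla P$. Now consider $(\bar\nabla_XP)(Y_1,\dots,Y_m)$. If $\sum\lambda_i\neq w$, it vanishes by \eqref{weight}, since $\bar\nabla$ preserves the splitting. If $\sum\lambda_i=w$ and $X\in E(\lambda')$ with $\lambda'\neq0$, it vanishes by the rule for $\bar\nabla P$. If $\sum\lambda_i=w$ and $X=\xi$, it equals $(\Lie_\xi P-wP)(Y_1,\dots,Y_m)=0$. The claim follows.

In particular $\eta$, $d\eta$ and each $g(\pi_\lambda\cdot,\pi_\lambda\cdot)$ are parallel. Hence so are $g$ and $S$, and $\bar\nabla$ is complete. The torsion $\bar T$ and the curvature $\bar R$ are invariant under the flow. Lowering an index with the parallel, invariant and non-degenerate form $d\eta+\eta\otimes\eta$, we see that they are parallel as well. This form pairs $E(\lambda)$ with $E(-\lambda)$, and $\bar R(\xi,Y)$ preserves the splitting, so \eqref{weight} also gives $\bar R(\xi,Y)=0$. Thus
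\begin{equation}\label{torsion}
\bar R(\xi,Y)=0,\qquad \bar T(\xi,Y)=SY,\qquad \eta(\bar T(X,Y))=2d\eta(X,Y).
\end{equation}

\emph{Step 2: the Lie algebra.} By Theorem \ref{nomizu}, the universal cover is $\widetilde M=G/L$, where $G$ preserves the contact metric structure. Write $\mathfrak g=\mathfrak l\oplus\mathfrak m$, and let $A\in\mathfrak m$ correspond to $\xi$. The algebra $\mathfrak l$ acts faithfully on $\mathfrak m$ by skew-symmetric maps which annihilate $A$. By \eqref{torsion}, $\ad A=0$ on $\mathfrak l$ and $\ad A=-S$ on $\mathfrak m$. So $\ad A$ is diagonalizable over $\R$, and its kernel is $\mathfrak z=\mathfrak l\oplus\R A$.

Let $B$ be the Killing form of $\mathfrak g$. It is negative definite on $\mathfrak l$, and $B(A,A)=\tr S^2>0$. Moreover $B(A,\mathfrak l)=0$, because the product of a symmetric and a skew-symmetric map is trace-free. Two eigenspaces of $\ad A$ are $B$-orthogonal unless their eigenvalues are opposite. Hence, extending $\eta$ by zero on $\mathfrak l$, we have
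\begin{equation}\label{killing}
B(A,\cdot)=B(A,A)\,\eta .
\end{equation}
For $X\in E(\lambda)$ and $Y\in E(-\lambda)$ with $\lambda\neq0$, it follows that
\begin{equation*}
-\lambda B(X,Y)=B([A,X],Y)=B(A,[X,Y])=-2B(A,A)\,d\eta(X,Y).
\end{equation*}
So $B$ is non-degenerate and $\mathfrak g$ is semisimple.

Choose a Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$ with $A\in\mathfrak p$. Then $\mathfrak z=(\mathfrak z\cap\mathfrak k)\oplus(\mathfrak z\cap\mathfrak p)$. The restriction of $B$ to $\mathfrak z$ has exactly one positive direction. Therefore $\mathfrak z\cap\mathfrak p=\R A$, and $\mathfrak z\cap\mathfrak k$, being the orthogonal complement of $A$ in $\mathfrak z$, equals $\mathfrak l$. Thus $\mathfrak g$ has real rank one. A compact ideal of $\mathfrak g$ would lie in $\mathfrak z\cap\mathfrak k=\mathfrak l$, which contains no non-zero ideal. So $\mathfrak g$ is simple.

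\emph{Step 3: identification with a model.} Let $N$ be the symmetric space of $\mathfrak g$, scaled so that $A\in\mathfrak p$ is a unit tangent vector $v$. The group $G$ acts transitively on $T_1N$, and the isotropy algebra of $v$ is $\mathfrak z\cap\mathfrak k=\mathfrak l$. The group $L$ is connected, since $\widetilde M$ is simply connected. We thus get an equivariant covering $\widetilde M\to T_1N$. By \eqref{killing}, it pulls the Liouville form back to $\eta$.

The bundles $E(\lambda)$ are characterized by their growth rates under the flow, so they correspond to those of \S\ref{models}. The group $L$ acts irreducibly on each of them. Hence, for $k>0$, the metric on $E(k)$ is a constant multiple of $|w|^2$. Since $\varphi$ exchanges $E(k)$ and $E(-k)$, this determines the metric on $E(-k)$. Therefore $g$ has the form \eqref{model}, and (II) holds.

Finally let $n\geq2$. Then $T_1N$ is simply connected, so $\widetilde M=T_1N$. We show that every automorphism $\gamma$ of this contact metric manifold is induced by an isometry of $N$. After composing with an element of $G$, we may assume that $\gamma(v)=v$. As $\gamma$ preserves $\bar\nabla$, it normalizes $G$. It thus induces an automorphism of $\mathfrak g$, that is, an isometry $\alpha$ of $N$.

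By \eqref{killing}, this automorphism fixes $A$. So $\alpha$ translates the geodesic through $v$, which is the unique axis of $\exp A$, by some distance $s$. For $k>0$, the determinant of $\alpha$ on the subspace $E(k)\subset\mathfrak g$ then has absolute value $e^{\pm ks\dim E(k)}$. But $\alpha$ acts there as the isometry $d\gamma_v$. Hence $s=0$ and $\alpha$ fixes $v$. The maps $\gamma$ and $\alpha$ of $T_1N$ agree at $v$ and induce the same automorphism of the transitive group $G$, so they coincide. Applying this to the deck transformations proves the last assertion.
\end{proof}

\begin{remark}\label{local}
Theorem \ref{main} has no local analogue. On $\R^{2n+1}$ take $\eta=dz-\sum y_i\,dx_i$ and
\begin{equation*}
g=\eta\otimes\eta+\frac12\sum_{i=1}^n\left(e^{2\lambda_iz}dx_i^2+e^{-2\lambda_iz}dy_i^2\right),
\end{equation*}
where the $\lambda_i$ are arbitrary functions of $(x,y)$. This metric is associated to $\eta$. The operator $S$ is independent of $z$ and has eigenvalues $\pm\lambda_i$ on $\D$. So \eqref{EL} holds, although the eigenvalues need not be constant and any number of them may vanish.
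\end{remark}

Next we compute the infimum of the energy. By Oseledets' theorem, at almost every point the Lyapunov exponents of $d\psi_t|_\D$ exist. Since $d\eta$ is preserved, they have the form $\pm\chi_1,\dots,\pm\chi_n$ with $\chi_i\geq0$.

\begin{theorem}\label{inf}
For every closed contact manifold $(M,\eta)$,
\begin{equation*}
\inf_g\E(g)=2\int_M(\chi_1^2+\dots+\chi_n^2)\,dv ,
\end{equation*}
where $g$ ranges over the metrics associated to $\eta$. The infimum is attained exactly by the metrics of Theorem \ref{main}.
\end{theorem}

\begin{proof}
Let $\mathcal H_x\cong Sp(2n,\R)/U(n)$ be the space of inner products on $\D_x$ compatible with $d\eta$. We give it the symmetric metric $\frac14\tr(g^{-1}\dot g)^2$, which makes it a Hadamard manifold. Associated metrics are the smooth sections of the bundle $\mathcal H$, and the flow acts by isometries between its fibres. By \eqref{lie}, the curve $t\mapsto(\psi_t^*g)_x$ has speed $|h|(\psi_tx)$.

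Fix an associated metric $g$ and put $\delta_T(x)=\dist(g_x,(\psi_T^*g)_x)$. Then $\delta_T^2$ is the sum of the squared logarithms of the singular values of $d\psi_T|_\D$. Also $\delta_T/T\leq\max|h|$. By Oseledets' theorem and dominated convergence,
\begin{equation}\label{limit}
\lim_{T\to\infty}\int_M\frac{\delta_T^2}{T^2}\,dv=2\int_M\sum_i\chi_i^2\,dv=:\Lambda .
\end{equation}
The Cauchy--Schwarz inequality gives $\delta_T(x)^2\leq T\int_0^T|h|^2(\psi_tx)\,dt$. Integrating over $M$, we get $\E(g)\geq\Lambda$. If $g$ is critical, then $\delta_T=T|h|$ by \eqref{growth}, and so $\E(g)=\Lambda$. Conversely, every minimizer is critical.

For the upper bound we average as in \cite{BN}. Let $g^T_x$ be the barycentre of the image of the uniform probability measure on $[0,T]$ under $t\mapsto(\psi_t^*g)_x$. This defines a smooth associated metric $g^T$. By equivariance, $(\psi_s^*g^T)_x$ is the barycentre obtained from the interval $[s,T+s]$. For $0<s<T$, couple the two measures by fixing $[s,T]$ and translating $[0,s]$ by $T$. Theorem \ref{sturm} gives
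\begin{equation*}
\dist\bigl(g^T_x,(\psi_s^*g^T)_x\bigr)\leq\frac1T\int_0^s\delta_T(\psi_tx)\,dt .
\end{equation*}
Dividing by $s$ and letting $s\to0$, we find that the operator $h^T$ of $g^T$ satisfies $|h^T|\leq\delta_T/T$. By \eqref{limit}, $\E(g^T)\to\Lambda$ as $T\to\infty$.
\end{proof}

We conclude with some consequences of Theorems \ref{main} and \ref{inf}.

\begin{corollary}
Let $(M^{2n+1},\eta)$ be a closed contact manifold with $n\geq2$. Then $\eta$ admits a critical metric if and only if one of the following holds:
\begin{enumerate}
\item[(i)] its Reeb flow preserves some Riemannian metric;
\item[(ii)] $(M,\eta)$ is a quotient $\Gamma\backslash T_1N$ as in Theorem \ref{main}, with its Liouville form.
\end{enumerate}
In particular, if $\pi_1(M)$ is finite, or more generally amenable, every critical metric is K-contact.
\end{corollary}

\begin{proof}
If the flow preserves a metric, the polar decomposition of $d\eta|_\D$ with respect to it yields an invariant associated metric, which is K-contact. The equivalence now follows from Theorem \ref{main}. In case (ii), $\pi_1(M)=\Gamma$ is a cocompact lattice in the isometry group of $N$, so it is not amenable.
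\end{proof}

\begin{corollary}
Let $M^{2n+1}$ be a closed contact metric manifold, and let $\mathfrak h$ be the entropy of its Reeb flow with respect to the normalized volume. Then
\begin{equation*}
\frac1{\operatorname{vol}M}\int_M\Ric(\xi,\xi)\,dv\leq2n-\frac2n\,\mathfrak h^2 .
\end{equation*}
Equality holds if and only if $M$ is K-contact or a $(\kappa,2)$-space.
\end{corollary}

\begin{proof}
By Pesin's formula \cite{Pesin}, $\mathfrak h$ is the mean value of $\sum\chi_i$. The Cauchy--Schwarz inequality and Theorem \ref{inf} give $\mathfrak h^2\leq n\E(g)/(2\operatorname{vol}M)$. By \eqref{energy}, this is the stated inequality. Equality holds exactly when $g$ is critical and the $\chi_i$ are all equal to one constant. By Theorem \ref{main}, the structure is then K-contact or modelled on a real hyperbolic space. Conversely, K-contact manifolds and $(\kappa,2)$-spaces are critical, and $h^2$ is a constant multiple of the identity on $\D$.
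\end{proof}

If the contact form is allowed to vary as well, only the K-contact minimizers remain.

\begin{corollary}
Let $\D$ be a cooriented contact structure on a closed manifold of dimension at least three. The infimum of $\E$ over all contact metric structures of volume one with contact distribution $\D$ is zero. It is attained if and only if $\D$ admits a K-contact structure.
\end{corollary}

\begin{proof}
Fix a contact form of volume one. By Ruelle's inequality and Pesin's formula, almost every ergodic component of the volume has entropy $\sum\chi_i$. So $\sum\chi_i$ is almost everywhere bounded by the topological entropy $\mathfrak h_{\rm top}$, and Theorem \ref{inf} gives $\inf_g\E(g)\leq2\mathfrak h_{\rm top}^2$. By \cite{AASS}, $\D$ has contact forms of volume one with arbitrarily small topological entropy. The last assertion holds because $\E(g)=0$ means $h=0$.
\end{proof}

The last corollary concerns the Jacobi $(\kappa,\mu)$-manifolds of Ghosh and Sharma \cite{GS}. Its proof uses the deformation of \cite{CM}.

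\begin{corollary}
Let $M$ be a closed contact metric manifold such that $R_{X\xi}\xi=\kappa X+\mu hX$ for all $X\in\D$, where $\kappa<1$ and $\mu$ are constants with $|1-\frac\mu2|<\sqrt{1-\kappa}$. Then $M$ is a $(\kappa,\mu)$-space, and $(M,\eta)$ is modelled on the unit tangent bundle of a real hyperbolic space.
\end{corollary}

\begin{proof}
Put $\lambda=\sqrt{1-\kappa}$, $c=1-\frac\mu2$ and $\ell=\sqrt{\lambda^2-c^2}$. All operators below are restricted to $\D$. By \cite[Proposition 7.1]{Blair}, the hypothesis gives $h^2=\lambda^2I$ and $\nabla_\xi h=\mu h\varphi$. Computing as in \eqref{lie}, we find that $P:=S-c\varphi$ satisfies
\begin{equation*}
\Lie_\xi P=0,\qquad P^2=\ell^2I,\qquad \Lie_\xi h=2hP .
\end{equation*}
The operator $Q=\ell^{-1}(\lambda I+ch/\lambda)$ is positive definite, with reciprocal eigenvalues $(\lambda\pm c)/\ell$. So $g'=g(Q\,\cdot,\cdot)$ defines an associated metric, for which $\varphi'=\varphi Q=hP/(\lambda\ell)$. It follows that $h'=\ell h/\lambda$ and $S'=P$. Hence $g'$ is critical, and $h'$ has only the eigenvalues $\pm\ell$ on $\D$.

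By Theorem \ref{main}, $g'$ is modelled on a real hyperbolic space, so it defines a $(\kappa',2)$-structure. The metric $g$ is obtained from $g'$ by multiplying by reciprocal constants along the two eigendistributions of $h'$. By \cite[Theorem 3.3 and Corollary 3.6]{CM}, it satisfies a nullity condition. The hypothesis on $R_{X\xi}\xi$ identifies the constants as $\kappa$ and $\mu$.
\end{proof}

\end{document}
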